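# Smoluchowski's equation for spheres that coalesce on contact: from Brownian motion to Kraichnan turbulence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $N$ small spheres that diffuse, are carried by a common incompressible random flow, and merge when they touch. Radii and diffusivities depend on the mass, and there is no mass cutoff. In the mean-free-path scaling we prove convergence, for all times, to the unique solution of a stochastic Smoluchowski equation with an explicit collision kernel. Without the flow, this derives Smoluchowski's equation from his original model. The flow may also have a full inertial range. The limit is then driven by rough Kraichnan noise, and the kernel passes from the Saffman–Turner law $R^3$ to the inertial-range law $R^{1+\xi}$.

## 1. Introduction

### 1.1 Previous results

The basic problem in coagulation theory is to derive the kinetic equation, including its collision kernel, from the motion of the particles.

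**Without a flow.** Lang and Nguyen [1] treated Brownian spheres that merge on contact, with radius and diffusivity independent of the mass. Hammond and Rezakhanlou [2] allowed mass-dependent diffusivities, replacing contact by a finite reaction rate; see [3, 4] for extensions of that model.

For Smoluchowski's own model (contact, radius $m^{1/3}$, diffusivity $m^{-1/3}$), Norris proved the two-particle collision estimate and outlined a derivation [5]. He later proved well-posedness of the equation [6]. Li [7] records the $N$-particle limit as open in general, and identifies the influence of large clusters as the obstacle. I know of no complete proof.

**With a common flow.** Flandoli and Huang [8] obtained an SPDE limit with smooth noise, finitely many masses and mass-independent diffusivity. In their scaling the kernel is the prescribed reaction rate and does not depend on the flow. They leave mass dependence open.

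In [9] they reach the mean-free-path scaling for a single species that annihilates at a finite rate, in a flow correlated on the particle scale. The limit is deterministic. Its reaction constant tends to a capacity when the rate is afterwards sent to infinity.

Pair-diffusion formulas such as (3) below are classical in physics [10, 11, 12].

### 1.2 The model

Let $\mathbb T=(\mathbb R/\mathbb Z)^3$, and write $|z|$ for the distance from $z$ to $0$. Fix $\xi\in[0,2)$ and set
$$N\varepsilon^{1+\xi}=1,\qquad \theta=\varepsilon^{2-\xi}=N\varepsilon^3 .$$

**The flow.** For each pair $\pm k\in\mathbb Z^3\setminus\{0\}$, take an orthonormal basis $f_1,f_2$ of $k^\perp$ and form the fields $\sqrt2f_i\cos 2\pi k\cdot x$ and $\sqrt2f_i\sin2\pi k\cdot x$. List all these fields as $e_j$, with wave vectors $k_j$. Let $W=(W^j)$ be independent Brownian motions.

An even spectrum $q_N\ge0$ defines the fields $\sigma_j^N=\sqrt{q_N(k_j)}\,e_j$ and the covariance
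$$Q_N(z)=\sum_kq_N(k)\Pi_k\cos2\pi k\cdot z,\qquad \Pi_k=I-k\otimes k/|k|^2 .$$
A limiting spectrum $q$ defines $\sigma_j$ and $Q$ in the same way. We consider two regimes, each with molecular diffusivities $\kappa_m$ and effective diffusivities $D_m$.

**(A) Large and small eddies, $\xi=0$.** Let $q\ge0$ be even and finitely supported. Let $\Phi\ge0$ be radial, continuous and compactly supported on $\mathbb R^3$. Either may vanish. Let $\kappa_m$ be nonincreasing, with $\kappa_m\ge cm^{-1/3}$ for some $c>0$. Set
$$q_N(k)=q(k)+\varepsilon^3\Phi(\varepsilon k),\qquad D_m=\kappa_m+\tfrac13\textstyle\int\Phi .$$

**(B) A full inertial range, $0<\xi<2$.** Let $\chi\ge0$ be continuous and compactly supported, with $\chi(0)=1$. Let $\kappa_m\ge0$ be bounded. Set
$$q(k)=|k|^{-3-\xi},\quad q_N(k)=q(k)\chi(\varepsilon|k|),\quad\Phi(p)=|p|^{-3-\xi}\chi(|p|),\quad D_m=0 .$$

**The particles.** The $N$ initial position–mass pairs are i.i.d. with law $u^0_m(x)\,dx$. The $u_m^0$ are bounded and vanish for $m>m_0$.

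A *cluster* is a set $S$ of initial particles, and its mass is the sum of their masses. A cluster of mass $m$ is a closed ball of radius $\varepsilon r_m$, where $0<r_m\le Cm^{1/3}$. Its centre solves
$$dX^S=\sum_j\sigma_j^N(X^S)\,dW^j+\sqrt{2\varepsilon^\xi\kappa_m}\,dB^S,\tag{1}$$
with an independent Brownian motion $B^S$ for each set $S$. The Itô and Stratonovich forms agree.

When two balls meet, they merge at their centre of mass. Several pairs may meet at one instant, at time $0$ or just after a merger. We then merge one pair at a time, following a fixed order on pairs of sets, until the balls are disjoint. All radii are $O(\theta^{1/3})$, so centres of mass are well defined for large $N$. Put
$$\mu_m^N(t)=\frac1N\sum_{S\text{ present at }t,\ \text{of mass }m}\delta_{X^S_t}.$$

### 1.3 Results

Define the longitudinal structure function and the kernel by
$$b(r)=\int_{\mathbb R^3}\Phi(p)\Big(1-\frac{p_1^2}{|p|^2}\Big)(1-\cos2\pi rp_1)\,dp,\tag{2}$$
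$$K(m,n)=4\pi\left(\int_{r_m+r_n}^\infty\frac{dr}{r^2\,(\kappa_m+\kappa_n+b(r))}\right)^{-1}.\tag{3}$$
Since $b(r)\le Cr^\xi$, we have $K(m,n)\le C(m+n)^{(1+\xi)/3}$. Let
$$\mathcal C_m(u)=\tfrac12\sum_{i+j=m}K(i,j)u_iu_j-u_m\sum_{n\ge1}K(m,n)u_n .$$
The limit equation is $du_m+\sum_j\sigma_j\cdot\nabla u_m\circ dW^j=(D_m\Delta u_m+\mathcal C_m(u))\,dt$ with $u(0)=u^0$. It means that, for smooth $\varphi$,
$$d\langle u_m,\varphi\rangle=\langle u_m,D_m\Delta\varphi+\tfrac12Q(0):\nabla^2\varphi\rangle dt+\sum_j\langle u_m,\sigma_j\cdot\nabla\varphi\rangle dW^j+\langle\mathcal C_m(u),\varphi\rangle dt.\tag{4}$$

A *solution* is a sequence of adapted, weakly continuous, nonnegative measure-valued processes satisfying (4). We require that, almost surely:

- they have densities for almost every $t$;
- $\sum_m m\|u_m(t)\|_1\le m_0$;
- $u_m\sum_nK(m,n)u_n\in L^1([0,T]\times\mathbb T)$ for all $m,T$.

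**Theorem 1.** *In regimes (A) and (B), equation (4) has a pathwise unique global solution $u$, and it conserves mass. For all $m$, $T<\infty$ and $\varphi\in C(\mathbb T)$,*
$$\sup_{t\le T}|\langle\mu^N_m(t)-u_m(t),\varphi\rangle|\longrightarrow0\quad\text{in probability.}$$

Write $R=r_m+r_n$. The theorem contains three new results.

1. **Smoluchowski's original model.** Take $q=\Phi=0$, $r_m\propto m^{1/3}$ and $\kappa_m\propto m^{-1/3}$. We obtain his equation with his kernel $4\pi(\kappa_m+\kappa_n)R$.

2. **Enhancement in the full coagulation system.** In (A), large eddies become transport noise, while any nonzero $\Phi$ strictly increases every $K(m,n)$. The mass cutoff and the equal diffusivities of [8] are not needed.

3. **A kinetic limit in rough turbulence.** Regime (B) has the new scaling $N\varepsilon^{1+\xi}=1$ and allows zero molecular diffusion. By dominated convergence, $b(r)\sim\gamma r^2$ at $0$ and $b(r)\sim b_\infty r^\xi$ at infinity, with $\gamma,b_\infty>0$. For $\kappa\equiv0$, formula (3) therefore gives
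$$K\sim12\pi\gamma R^3\quad(R\to0),\qquad K\sim4\pi(1+\xi)b_\infty R^{1+\xi}\quad(R\to\infty).$$
The first is the Saffman–Turner law [13], with the prefactor appropriate to a white-in-time flow. For Richardson's exponent $\xi=4/3$, the second is $R^{7/3}$.

The exact Saffman–Turner kernel arises when the dissipation length is then made large compared with the radii.

**Corollary 2.** *In (B) with $\kappa\equiv0$, let $u^\ell$ be the limit obtained with cutoff $\chi(\ell\,\cdot)$ and radii $\ell^{(2-\xi)/3}r_m$. As $\ell\to\infty$, $u^\ell$ converges to the unique solution of (4) with kernel $12\pi\gamma(r_m+r_n)^3$. The convergence holds in $L^\infty(\Omega\times[0,T])$ for the norm $\sum_m m\|\cdot\|_1$.*

We assume a homogeneous flow, which [8] does not. We do not treat inertia or a mass-dependent coupling to the flow.

**Method.** The proof has three main new ingredients.

- An exact renewal property replaces heat-kernel bounds on correlations (§3).
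- A two-replica argument controls large clusters (§4).
- A Gaussian barrier gives uniqueness when the diffusivities decay with mass (§6).

**Conventions.** Constants $C,c$ may depend on the data, on $T$, on test functions and on the masses under discussion. They never depend on $N$ or $\delta$, and $N$ is always large. We use the fact that equations such as (1) generate flows of smooth volume-preserving diffeomorphisms, whose spatial derivatives are $\frac13$-Hölder in time [14].

## 2. Two particles

Fix masses $m,n$ and let $R=r_m+r_n$. The difference of two solutions of (1) has generator $a^N:\nabla^2=\operatorname{div}(a^N\nabla)$, where
$$a^N(z)=\varepsilon^\xi(\kappa_m+\kappa_n)I+Q_N(0)-Q_N(z).$$

**Lemma 3.**

(i) *$a^N(z)\le C(|z|+\varepsilon)^\xi I$, with $C$ independent of $m,n$.*

(ii) *$a^N(z)\ge c|z|^\xi I$ for $|z|\ge\varepsilon R$.*

(iii) *Locally uniformly on $\mathbb R^3$,*
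$$\varepsilon^{-\xi}a^N(\varepsilon y)\to a(y)=(\kappa_m+\kappa_n)I+\int\Phi(p)\Pi_p(1-\cos2\pi p\cdot y)\,dp .$$
*Moreover $a(y)y=\alpha(|y|)y$, where $\alpha=\kappa_m+\kappa_n+b$.*

*Proof.* Part (iii) follows from convergence of Riemann sums and rotation invariance. In (B) the integrand is $O(|p|^{-1-\xi})$ near the origin, which is integrable.

In (A), parts (i) and (ii) follow from $0\le Q_N(0)-Q_N(z)\le CI$. In (B), part (i) follows from $\sum_k|k|^{-3-\xi}\min(1,|k|^2|z|^2)\le C|z|^\xi$.

For (ii) in (B), suppose that $|z_N|^{-\xi}\,v_N\cdot a^N(z_N)v_N\to0$ along a subsequence, with unit vectors $v_N\to v$ and with $z_N\to z$.

If $z\ne0$, Fatou's lemma gives $\sum_k q(k)|\Pi_kv|^2(1-\cos2\pi k\cdot z)=0$. This is impossible, because $\{k:k\cdot z\notin\mathbb Z\}$ is the complement of a proper subgroup and so is not contained in a line.

If $z=0$, we may assume $\varepsilon/|z_N|\to s\le1/R$ and $z_N/|z_N|\to e$. Riemann sums of mesh $|z_N|$ then give
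$$\int|p|^{-3-\xi}\chi(s|p|)|\Pi_pv|^2(1-\cos2\pi p\cdot e)\,dp=0,$$
which is also impossible. ∎

Let $\tau$ be the first contact time, and $\mathbb P_z$ the law when the initial difference is $z$. By (ii), $\tau$ is almost surely finite. Put
$$V(t)=\int_{\mathbb T}\mathbb P_z(\tau\le t)\,dz,\qquad g^N_\delta(z)=\frac N\delta\,\mathbb P_z(\tau\le\delta).$$

**Lemma 4.**

(a) *For all $s,t\ge0$, $\int\mathbb P_z(\tau\in[s,s+t])\,dz\le V(t)\le C(t+\theta)/N$.*

(b) *For fixed $\delta>0$, the sequence $g_\delta^N$ is precompact in $L^1(\mathbb T)$. Every limit point $g_\delta\ge0$ satisfies $\int g_\delta=K(m,n)$ and $\int_{|z|>\rho}g_\delta\le C_\rho\delta$ for all $\rho>0$.*

*Proof.* For $\lambda>0$ let $h=h_\lambda=\mathbb E_ze^{-\lambda\tau}$. It equals $1$ on $B=\{|z|\le\varepsilon R\}$. Outside $B$ it is the classical solution of $\operatorname{div}(a^N\nabla h)=\lambda h$. So $h$ minimises
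$$\mathcal E(f)=\int\nabla f\cdot a^N\nabla f+\lambda f^2$$
among Lipschitz functions equal to $1$ on $B$, and it is $\mathcal E$-orthogonal to those vanishing on $B$. Testing with $1-h$ and with $(h\wedge k)-k$, for $0<k\le1$, gives
$$\mathcal E(h)=\lambda\int h,\qquad\mathcal E(h\wedge k)\le k\,\mathcal E(h).\tag{5}$$
The inequality is trivial for $k>1$.

*Upper bound.* For $L>R$ let $I_L=\int_R^L(r^2\alpha)^{-1}dr$. Take $f(z)=F(|z|/\varepsilon)$, where $F(r)=I_L^{-1}\int_r^L(s^2\alpha(s))^{-1}ds$ on $[R,L]$, extended by $1$ and $0$. Lemma 3(iii) gives
$$N\mathcal E(h)\le C(1+\lambda\theta),\qquad\limsup_NN\mathcal E(h)\le4\pi/I_L .$$
With $\lambda=1/t$ we get $V(t)\le e\int h\le C(t+\theta)/N$. The first inequality in (a) holds because Lebesgue measure is stationary for the difference process.

*Lower bound.* Use Lemma 3(ii) and (iii) on the shell $\varepsilon R\le|z|\le\varepsilon L$, and Cauchy–Schwarz along rays:
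$$N\mathcal E(h)\ge\frac{1-o(1)}{I_L}\int_{S^2}(1-h(\varepsilon L\omega))^2d\omega .$$
For $r\in[1/8,1/4]$ we also have
$$h(\varepsilon L\omega)^2\le2h(r\omega)^2+C(\varepsilon L)^{-1-\xi}\int_{\varepsilon L}^{1/4}s^{2+\xi}|\partial_sh(s\omega)|^2ds .$$
Integrating in $r$ and $\omega$ gives $\int h(\varepsilon L\omega)^2d\omega\le C_\lambda(N^{-1}+L^{-1-\xi})$. Letting $N\to\infty$ and then $L\to\infty$, we conclude that $N\lambda\int h_\lambda\to K(m,n)$ for every $\lambda>0$.

By the continuity theorem for Laplace transforms,
$$Ne^{-t}\,dV(t)\to K(m,n)e^{-t}\,dt\quad\text{weakly on }[0,\infty).\tag{6}$$
In particular $\int g^N_\delta\to K(m,n)$.

*Compactness.* Fix $\lambda$ and let $G=Nh_\lambda$. By (5), $\mathcal E(G\wedge k)\le Ck$. Since $\xi<2$, we can choose $6/5<p<6/(3+\xi)$. Then $|z|^{-\xi p/(2-p)}$ is integrable. As $\nabla G=0$ on $B$, Hölder's inequality and Lemma 3(ii) give $\|G\wedge k\|_{W^{1,p}}\le C\sqrt k$.

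The Sobolev exponent $p^*=3p/(3-p)$ exceeds $2$. Hence $|\{G\ge k\}|\le Ck^{-p^*/2}$, and $\|(G-k)^+\|_1\to0$ as $k\to\infty$, uniformly in $N$. By Rellich's theorem, $(Nh_\lambda)_N$ is precompact in $L^1$.

The same is therefore true of $z\mapsto N\mathbb E_zP(\tau)$ for any finite sum $P(t)=\sum_{j\ge1}c_je^{-jt}$. By (6),
$$\limsup_N\|\delta g_\delta^N-N\mathbb E_\cdot P(\tau)\|_1\le K(m,n)\int_0^\infty|1_{[0,\delta]}-P|\,dt .$$
By Weierstrass approximation in the variable $e^{-t}$, the right side can be made arbitrarily small. So $g_\delta^N$ is precompact.

*Localisation.* Take a smooth $\psi\ge0$ that vanishes for $|z|\le\rho/2$ and equals $1$ for $|z|\ge\rho$. Then $\lambda\int h\psi=\int h\,a^N:\nabla^2\psi\le C_\rho\int h$. Now use $g^N_\delta\le eN\lambda h_\lambda$ with $\lambda=1/\delta$. ∎

## 3. An exact renewal property

A *script* on a set of initial particles with given masses is a finite list of steps. Each step names two of the clusters left by the previous steps. It either merges them or deletes a specified one of them.

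In the *scripted process*, clusters follow (1) and pass through each other. Step $l$ is executed at the first time $\tau_l\ge\tau_{l-1}$ at which its two balls meet, with $\tau_0=0$.

**Lemma 5.** *Run a script of $p$ steps from independent uniform positions. The increments $\tau_l-\tau_{l-1}$ are independent, and each has the distribution function $V$ for the two masses involved. Given $\tau_1,\dots,\tau_p$, on the event $\tau_p\le t$, the remaining positions at time $t$ are independent and uniform.*

*Proof.* Let $Y$ be the position of the cluster left by the first step. Condition on all Brownian motions and on the initial positions of the first pair. This determines $(\tau_1,Y)$. Each other position at time $\tau_1$ is the image of an independent uniform point under a volume-preserving map. So the other positions are i.i.d. uniform and independent of $(\tau_1,Y)$.

The flow is homogeneous in law, so $(\tau_1,Y+z)$ has the law of $(\tau_1,Y)$ for every $z$. Hence $Y$ is uniform and independent of $\tau_1$.

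The configuration after the first step is thus i.i.d. uniform and independent of $\tau_1$. Apply the strong Markov property and induct. After the last step, volume preservation keeps the configuration i.i.d. uniform. ∎

Consider scripts of bounded total mass, and let $\theta\le\delta\le1$. Require that $\tau_p\le t\le T+1$ and that $i$ specified steps fall in a given interval of length $\delta$. By Lemmas 4(a) and 5, the positions at time $t$ have, on this event, a density bounded by
$$CN^{-p}\delta^i.\tag{7}$$
Given the masses, the actual initial positions are independent with bounded densities. So (7) holds for them too.

A script on $k$ particles that leaves $d$ clusters has $k-d$ steps. There are at most $CN^k$ choices of the set and the script. Therefore
$$\mathbb E\,\#\{\text{scripts that finish by }T+1,\text{ leave }d\text{ clusters, and have }i\text{ steps in the interval}\}\le CN^d\delta^i .\tag{8}$$

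We now connect scripts to the true system. When a cluster $S$ disappears, we continue to solve (1) for $X^S$, and call this its *continuation*.

Suppose disjoint clusters $S_1,\dots,S_d$ each appear at some time. The mergers that built them, in their true order, form a script on their union. *Its scripted process has the true merger times and the trajectories $X^{S_i}$.* This follows by induction on the steps, since two coexisting clusters cannot touch unless one of them merges at that instant.

In particular, for bounded masses, $t\le T$ and $F\ge0$, (7) gives
$$\mathbb E\sum_{S\ne S'\text{ present at }t}F(X_t^S,X_t^{S'})\le CN^2\iint F .\tag{9}$$

We also use the following fact, proved by mollification and Fatou's lemma. For a random finite measure $\nu$ on $\mathbb T$,
$$\mathbb E[\nu\otimes\nu]\le A\,dx\,dy\quad\Longrightarrow\quad\nu\text{ has a density and }\mathbb E\|\nu\|_2^2\le A.\tag{10}$$

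Fix masses $m,n\le M$ and a window $(s,s+\delta]$ with $s\le T$. Among ordered pairs of clusters of masses $(m,n)$, define:

- $\mathcal T$, the pairs that merge with each other in the window;
- $\mathcal G$, the pairs present at time $s$ whose continuations touch in the window.

Let $L_s$ count the mergers in the window between a cluster of mass $m$ or $n$ and a cluster of mass greater than $M$.

**Lemma 6.**
$$\mathbb E(|\mathcal T|+|\mathcal G|)\le CN\delta,\qquad\mathbb E(|\mathcal T|^2+|\mathcal G|^2)\le C(N^2\delta^2+N\delta),$$
$$\mathbb E|\mathcal T\triangle\mathcal G|\le C_MN\delta^2+2\,\mathbb EL_s .$$

*Proof.* In each case we take the script that builds the clusters involved. We append the relevant first contacts in chronological order, as deletion steps, and apply (8).

One pair gives $(d,i)=(1,1)$. Two disjoint pairs give $(2,2)$. A *fork*, meaning a cluster with two distinct partners in $\mathcal G$, gives $(1,2)$: delete each partner at its contact. Distinct mergers in $\mathcal T$ produce disjoint clusters, since the products have equal mass and clusters are nested or disjoint. This proves the first two bounds.

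If $(S,S')\in\mathcal T\setminus\mathcal G$, one of the two clusters was formed in the window. This gives $(d,i)=(1,2)$.

If $(S,S')\in\mathcal G\setminus\mathcal T$, one of them merges with a third cluster no later than the contact of their continuations. Take the first such merger, say of $S$ with $S''$.

- If $S''$ has mass at most $M$, build $S,S',S''$, delete $S''$ when it meets $S$, and then let $S$ meet $S'$. This gives $(1,2)$.
- Otherwise the merger is counted by $L_s$. A cluster with $k$ partners lies in at most $2k\le2+2k(k-1)$ ordered pairs. So the number of these pairs is at most $2L_s$ plus a constant times the number of forks. ∎

## 4. Large clusters

Let $J_{mn}^N(t,\varphi)$ be $N^{-1}$ times the sum of $\varphi(X^S)$, evaluated at the merger time, over ordered pairs $(S,S')$ of masses $(m,n)$ that merge during $[0,t]$. Clusters of mass $m$ are disjoint, so $\sum_nJ^N_{mn}(t,1)\le1$.

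**Proposition 7.** *For $M\ge m$, with $C$ independent of $M$,*
$$\limsup_N\ \mathbb E\sum_{n>M}J^N_{mn}(T,1)\le CM^{-(2-\xi)/6}.$$

*Proof.* Condition on the masses. Fix a set $S$ of $k$ initial particles with total mass $m$, and a script that merges them into one cluster. Let $\tau$ be its completion time and $Z_t$, $t\ge\tau$, the resulting trajectory. The *environment* is the true dynamics run with only the particles outside $S$, driven by the same Brownian motions.

In the full system, the particles outside $S$ follow the environment until the first merger across the two sets. The fixed order on pairs ensures this also within a single instant.

Let $H$ be the event that the ball at $Z_t$ meets an environment cluster of mass greater than $M$ for some $t\in[\tau,T]$. Clusters that exist only for an instant are included. It suffices to prove
$$\mathbb P(H)\le CN^{1-k}\big(M^{-(2-\xi)/3}+\theta\log N\big)^{1/2},\tag{11}$$
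since we can then sum over $k\le m$, over $S$ and over scripts. At the cost of a constant, we take the initial positions in $S$ to be uniform.

**Step 1: markers.** A cluster has *level* $l$ if its mass lies in $[2^l,2^{l+1})$. We need only the levels with $M/2<2^l\le m_0N$.

Two clusters of level $l$ merge into one of level $l+1$. So the environment clusters of level $l$ form increasing chains, and different chains involve disjoint sets of initial particles. There are at most $m_0N2^{-l}$ chains. Number them in order of appearance.

The *marker* $Y$ of a chain starts when the chain appears and follows the centre of its current member. After the chain ends, it follows the continuation of the last member. It is adapted and right-continuous.

Absorbing a mass $n'$ within the chain moves $Y$ by at most $C(n'2^{-l})\varepsilon2^{l/3}$. The absorbed masses sum to at most $2^l$. Put $\rho_l=C_1\varepsilon2^{l/3}$, with $C_1\ge1$ large. Then:

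- the jumps of $Y$ have total length at most $\rho_l$;
- contact of $Z$ with a member of the chain at time $t$ implies $|Z_t-Y_t|\le\rho_l$.

We say that $Z$ is *close* to $Y$ when $|Z_t-Y_t|\le\rho_l$.

**Step 2: persistence.** Suppose $Z$ is close to $Y$ at a stopping time. The continuous part of $Z-Y$ is a martingale. Until its increment reaches $\rho_l$, we have $|Z-Y|\le3\rho_l$. During this time its quadratic variation grows at rate at most $C\rho_l^\xi$, by Lemma 3(i).

By Doob's inequality, with conditional probability at least $1/2$, the bound $|Z-Y|\le3\rho_l$ persists for a further time $\theta_l=c\rho_l^{2-\xi}$. Here $c$ does not depend on $C_1$. Taking $C_1$ and then $N$ large, we have $\theta\le\theta_l\le1$.

**Step 3: a uniformly placed tracer.** Let $\mathcal H$ be the $\sigma$-field generated by $W$ and the entire environment. Start a solution of (1) with label $S$ from $x$ at time $s$. Let $p_s(x)$ be the conditional probability, given $\mathcal H$, that it comes close to some marker during $[s,T]$.

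By volume preservation, the time it spends within $3\rho_l$ of a given marker before $T+1$, integrated over $x$, is at most $C\rho_l^3$. Step 2 applies to this tracer as well. Hence
$$\mathbb E\int p_s\,dx\le C\sum_lN2^{-l}\frac{\rho_l^3}{\theta_l}\le C\sum_{2^l>M/2}2^{-l(2-\xi)/3}\le CM^{-(2-\xi)/3}.\tag{12}$$
Let $O_s$ be the union of the closed balls of radius $3\rho_l$ around the markers at time $s$. Then
$$|O_s|\le C\sum_lN2^{-l}\rho_l^3\le C\theta\log N.\tag{13}$$

**Step 4: two replicas.** The birthplace of $Z$ is correlated with the environment through $W$. We show that it is nevertheless spread out, given $W$. For $0\le j\le\lceil T/\theta\rceil$, put $s_j=j\theta$ and
$$\nu_j(dx)=\mathbb P\big(\tau\in(s_j-\theta,s_j],\ Z_{s_j}\in dx\mid W\big).$$
Conditioning on $\mathcal H$ gives the same measure, because the two systems are independent given $W$.

Let $k\ge2$. The measure $\mathbb E[\nu_j\otimes\nu_j]$ describes two copies of the scripted process that share $W$ and are otherwise independent. List their steps in chronological order, breaking ties in favour of the first copy. This produces one of boundedly many scripts on $2k$ particles, whose scripted process agrees with the two copies. It has $2k-2$ steps, two of which fall in $(s_j-\theta,s_j]$. By (7) and (10),
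$$\mathbb E\|\nu_j\|_2^2\le C\theta^2N^{2-2k}.$$
If $k=1$, then $\nu_0$ is Lebesgue measure and the other $\nu_j$ vanish. In both cases
$$\sum_j\big(\mathbb E\|\nu_j\|_2^2\big)^{1/2}\le CN^{1-k}.\tag{14}$$

**Step 5: conclusion.** Suppose $\tau\in(s_j-\theta,s_j]$. If $Z$ first comes close to a marker by time $s_j$, then Step 2 gives $Z_{s_j}\in O_{s_j}$ with conditional probability at least $1/2$. Later approaches are governed by $p_{s_j}$, since the increments of $B^S$ after $s_j$ are independent of $\mathcal H$ and the past. Thus
$$\mathbb P(H)\le\sum_j\mathbb E\int\big(2\cdot1_{O_{s_j}}+p_{s_j}\big)\,d\nu_j .$$
Cauchy–Schwarz, the bound $p_s^2\le p_s$, and (12)–(14) give (11). ∎

## 5. Limit points solve the equation

**Lemma 8.** *Let $m,n\le M$, $t\le T$ and $0<\delta\le1$. For smooth $\varphi$,*
$$\limsup_N\mathbb E\Big|J^N_{mn}(t,\varphi)-\int_0^t\frac1{N^2}\sum_{S\ne S'}\varphi(X_s^S)g_\delta^N(X_s^S-X_s^{S'})\,ds\Big|\le C_M\delta^{1/4}+CM^{-(2-\xi)/6}.$$
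*The sum is over the pairs of masses $(m,n)$ present at time $s$, and $C$ is independent of $M$.*

*Proof.* Write $J(t)=J^N_{mn}(t,\varphi)$. For the window $(s,s+\delta]$ put
$$\Gamma_s=N^{-1}\sum_{(S,S')\in\mathcal G}\varphi(X^S_s).$$
By the Markov property, the integrand in the statement is $\delta^{-1}\mathbb E[\Gamma_s\mid\mathcal F_s]$.

The variables $\Gamma_s-\mathbb E[\Gamma_s\mid\mathcal F_s]$ are orthogonal at times more than $\delta$ apart. By Lemma 6,
$$\mathbb E\Big|\frac1\delta\int_0^t(\Gamma_s-\mathbb E[\Gamma_s\mid\mathcal F_s])\,ds\Big|^2\le C(\delta+N^{-1}).$$

A solution of (1) is a Brownian motion with bounded covariance. It moves more than $\delta^{1/4}$ in the window with probability at most $C\delta^2$. Each cluster is the first member of at most one pair in $\mathcal T$. Lemma 6 therefore gives
$$\mathbb E|J(s+\delta)-J(s)-\Gamma_s|\le C_M\delta^{5/4}+CN^{-1}\mathbb EL_s .$$
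Divide by $\delta$ and integrate over $s\in[0,t]$. Proposition 7, on $[0,T+1]$, bounds the contribution of $L_s$.

Finally, by (8), $\delta^{-1}\int_0^t(J(s+\delta)-J(s))\,ds$ differs from $J(t)$ by at most $C\delta$ in $L^1$. ∎

**Proposition 9.** *The laws of $(\mu^N,W)$ are tight in Skorokhod space. Every limit point has continuous paths and is a solution of (4).*

*Proof.* Let $\mu^N(0-)$ be the initial configuration before any merger. Itô's formula gives
$$\begin{aligned}\langle\mu_m^N(t),\varphi\rangle={}&\langle\mu_m^N(0-),\varphi\rangle+\int_0^t\langle\mu^N_m,(\varepsilon^\xi\kappa_mI+\tfrac12Q_N(0)):\nabla^2\varphi\rangle ds\\&+\sum_j\int_0^t\langle\mu_m^N,\sigma^N_j\cdot\nabla\varphi\rangle dW^j+\tfrac12\sum_{i+n=m}J^N_{in}(t,\varphi)-\sum_nJ^N_{mn}(t,\varphi)+o(1).\end{aligned}\tag{15}$$
The remainder tends to zero in probability, uniformly on $[0,T]$. It consists of the molecular martingale, whose bracket is $O(1/N)$, and an $O(\varepsilon)$ error from placing new clusters at centres of mass.

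*Tightness.* The drift and the bracket have bounded rates. By Lemma 6, the probability that $J^N_{mn}(\cdot,1)$ increases by more than $\eta$ on some interval of a $\delta$-grid is at most $C\eta^{-2}(\delta+1/N)$. By (8), $\mathbb EJ_{mn}^N(0,1)\le C\theta$. Proposition 7 controls the tail of the sum over $n$.

So each $\langle\mu^N_m,\varphi\rangle$ is tight, with continuous limits. The subprobability measures on $\mathbb T$ form a compact space, and tightness follows.

Let $(u,W)$ be a limit point. Then $W$ is a Brownian motion in the joint filtration, and $\sum_m m\|u_m(t)\|_1\le m_0$. By (9) and (10), $u_m(t)$ has a density, with $\sup_{t\le T}\mathbb E\|u_m(t)\|_2^2\le C$.

*Collision terms.* Fix $t$ and $\varphi$. Pass to a subsequence along which all $J^N_{mn}(t,\varphi)$ and $J^N_{mn}(t,1)$ converge jointly in law with $(\mu^N,W)$. By Lemma 4, we may also assume $g_\delta^N\to g_\delta$ in $L^1$ for all mass pairs and all $\delta=1,\frac12,\frac13,\dots$

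By (9), replacing $g_\delta^N$ in Lemma 8 by a continuous function $g$ costs at most $C\|g_\delta^N-g\|_1$. For continuous $g$ the diagonal terms are $O(1/N)$, and we can pass to the limit. Letting $g\to g_\delta$ in $L^1$ gives
$$\mathbb E\Big|J_{mn}(t,\varphi)-\int_0^t\langle u_m\,(g_\delta*u_n),\varphi\rangle ds\Big|\le C_M\delta^{1/4}+CM^{-(2-\xi)/6}.$$
By Lemma 4(b), $g_\delta*u_n\to K(m,n)u_n$ in $L^2(\Omega\times[0,T]\times\mathbb T)$ as $\delta\to0$. Let $\delta\to0$ and then $M\to\infty$. We obtain
$$J_{mn}(t,\varphi)=K(m,n)\int_0^t\langle u_mu_n,\varphi\rangle ds .$$
Proposition 7 lets us sum over $n$. Taking $\varphi=1$ shows that the loss term has integral at most $1$.

*Linear terms.* We have $\varepsilon^\xi\kappa_mI+\frac12Q_N(0)\to D_mI+\frac12Q(0)$ and $q_N(k)\to q(k)$. Joint convergence of adapted integrands and their Brownian drivers implies joint convergence of the stochastic integrals [15]. This handles the modes with $|k_j|\le L$.

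Let $Q_N^{>L}$ be the covariance of the remaining modes. By (9) and Parseval's identity, their expected bracket is at most
$$C/N+C\|Q_N^{>L}\|_2\le C/N+C\sup_{|k|>L}q_N(k)^{1/2}.$$
This vanishes as $N\to\infty$ and then $L\to\infty$. The corresponding tail in (4) vanishes because $\sum_k q(k)<\infty$. Hence (15) converges to (4). ∎

## 6. Uniqueness

### 6.1 The linear equation

For $D,\lambda\ge0$ and adapted $f$, consider in the weak sense
$$dw+\sum_j\sigma_j\cdot\nabla w\,dW^j=\big(D\Delta w+\tfrac12Q(0):\nabla^2w-\lambda w+f\big)dt .\tag{16}$$
The next lemma is in the spirit of [16]. Its Fourier argument follows [17, 18].

**Lemma 10.** *Let $w$ solve (16) with $\lambda=0$ and deterministic $w(0)\in L^\infty$. Suppose $w$ has a density for almost every $t$, and that $\sup_{t\le T}\|w(t)\|_1$ and $\int_0^T\|f\|_1dt$ have deterministic bounds. Then almost surely, for almost every $t$:*

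(a) *$w(t)\le\|w(0)\|_\infty+\int_0^t\|f^+\|_\infty ds$.*

(b) *If $w(0)=0$, then $\|w(t)\|_1\le\int_0^t\langle f,\varsigma\rangle ds$, for a function $\varsigma$ with $|\varsigma|\le1$ and $\varsigma w=|w|$.*

*Proof.* We first show that (16) has at most one adapted solution in $L^2(\Omega\times[0,T];L^1)$. Let $\tilde w$ be the difference of two solutions, and $y_k(t)$ the second moment of the modulus of its $k$th Fourier coefficient. Itô's formula gives
$$y_k'\le4\pi^2\sum_lq(l)|\Pi_lk|^2(y_{k-l}-y_k),\qquad y_k(0)=0.$$
So $Y_k=\int_0^Te^{-t}y_k\,dt$ satisfies
$$Y_k\le4\pi^2\sum_lq(l)|\Pi_lk|^2(Y_{k-l}-Y_k).$$
By the Riemann–Lebesgue lemma and dominated convergence, $Y_k\to0$ as $|k|\to\infty$. Thus $Y$ attains its maximum, and the inequality there forces $Y=0$.

Next suppose that $f$ is bounded and $q$ has finite support. Let $P_{s,t}$ be transport by the flow of $\sum_j\sigma_jdW^j+\sqrt{2D}\,dB$, averaged over an auxiliary Brownian motion $B$. This operator preserves positivity, constants and integrals. By Itô's formula, the solution is
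$$e^{-\lambda t}P_{0,t}w(0)+\int_0^te^{-\lambda(t-s)}P_{s,t}f(s)\,ds.$$
It is bounded, and it satisfies (a) and
$$\|w(t)\|_1\le e^{-\lambda t}\|w(0)\|_1+\int_0^te^{-\lambda(t-s)}\|f(s)\|_1ds.\tag{17}$$

For general $q$, truncate the spectrum and take a weak limit in $L^2(\Omega\times[0,T]\times\mathbb T)$. The linear equation passes to the limit. So do both bounds, since they define closed convex sets. For general $f$, truncate $f$ and use (17) to pass to the limit. By uniqueness, the given $w$ satisfies (a) and (17).

For (b), note that $w$ also solves (16) with any $\lambda>0$ and source $f+\lambda w$. Hence
$$\|w(t)\|_1\le y(t):=\int_0^te^{-\lambda(t-s)}\|f+\lambda w\|_1ds .$$
It follows that $y'\le\int(|f+\lambda w|-\lambda|w|)\,dx$. The integrand is bounded by $|f|$. As $\lambda\to\infty$, it tends to $f\operatorname{sgn}w$ where $w\ne0$, and to $|f|$ elsewhere. ∎

Lemma 10 applies to solutions of (4). Indeed, testing (4) with $1$ and inducting on $m$ gives deterministic $L^1$ bounds on the gain and loss terms.

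### 6.2 A moment bound for every solution

**Lemma 11.** *Every solution satisfies $\sum_mm^2u_m\in L^\infty([0,T]\times\mathbb T)$ almost surely. In (B), $\sum_m m^3u_m\le C$ for a deterministic $C$, and the proof uses only that $K$ is symmetric and $0\le K(m,n)\le C(m+n)$.*

*Proof.* For any weights $\phi_m\ge0$,
$$\sum_{m\le M}\phi_m\mathcal C_m(u)\le\tfrac12\sum_{i+j\le M}K(i,j)u_iu_j(\phi_{i+j}-\phi_i-\phi_j).\tag{18}$$

**Regime (B).** All $D_m$ are equal, so $w_p=\sum_{m\le M}m^pu_m$ solves (16). For $p=1$ the source is nonpositive, and Lemma 10(a) gives $w_1\le C$. For $p=3$ the source is at most $Cw_1w_3$. Since $w_3\le M^2w_1$ is bounded, Lemma 10(a) and Gronwall's lemma give $w_3\le C$, uniformly in $M$.

**Regime (A).** Without a flow, one uses that $D^{3/2}$ times the heat kernel of $D\Delta$ increases with $D$ [19, 6]. We construct a substitute for that kernel.

Let $\Psi_t$ be the flow of the smooth field $\sum_j\sigma_jdW^j$, and put $v_m(t)=u_m(t)\circ\Psi_t$. Apply Itô's product rule to $\langle u_m,\varphi\circ\Psi_t^{-1}\rangle$. This can be done term by term in Fourier series, because $\varphi\circ\Psi_t^{-1}$ is a smooth solution of the transport equation. We get, weakly,
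$$\partial_tv_m=D_m\operatorname{div}(A_t\nabla v_m)+\mathcal C_m(v),\qquad A_t=(\nabla\Psi_t)^{-1}(\nabla\Psi_t)^{-\top}.$$

Fix the realisation; constants may now depend on it. On $[0,T]\times\mathbb T$, the matrix $A$ is uniformly elliptic, has bounded spatial derivatives, and is $\frac13$-Hölder in time.

Fix $t\le T$, $y\in\mathbb T$ and $\iota\in(0,1)$. For $s\in[0,t]$ write
$$\tau=t+\iota-s,\quad z=x-y,\quad G=A_t(y)^{-1},\quad\beta=\tau+\Lambda\tau^{4/3}.$$
Let $0\le\zeta\le1$ be a smooth cutoff, equal to $1$ for $|z|\le1/8$ and to $0$ for $|z|\ge1/4$. For $0<D\le D_1$ define
$$H^D(s,x)=\zeta(z)(D\beta)^{-3/2}\exp\Big(-\frac{z\cdot Gz}{4D\beta}+\Lambda'\tau^{1/3}\Big).$$
For large $\Lambda,\Lambda'$, we claim the following, uniformly in $t,y,\iota,D$.

1. $D^{3/2}H^D$ is nondecreasing in $D$.
2. $\int H^Ddx\le C$ and $\int\sup_DD^{1/2}H^Ddx\le C$.
3. $H^D(t,x)\ge c(D\iota)^{-3/2}$ when $|z|^2\le D\iota$ and $\iota$ is small.
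4. $\partial_sH^D+D\operatorname{div}(A_s\nabla H^D)\le C$.

Properties 1 and 3, and the first half of 2, are immediate. For the second half of 2, property 1 gives
$$\sup_DD^{1/2}H^D\le C\sum_{j\ge0}2^{-j/2}H^{2^{-j}D_1}.$$

For property 4, a computation in the region $|z|<1/8$ gives
$$\frac{\partial_\tau H^D-D\operatorname{div}(A_s\nabla H^D)}{H^D}=\frac{\beta'z\cdot Gz-Gz\cdot A_sGz}{4D\beta^2}+\frac{\operatorname{tr}(A_sG)-3\beta'+(\operatorname{div}A_s)\cdot Gz}{2\beta}+\frac{\Lambda'}{3\tau^{2/3}} .$$
If also $|z|\le\tau^{1/3}$, then $|A_s(x)-G^{-1}|\le C\tau^{1/3}$. For large $\Lambda$ the first term is then nonnegative. The second is at least $-C_\Lambda\tau^{-2/3}$, so the sum is nonnegative for large $\Lambda'$.

At all other points $|z|\ge c\tau^{1/3}$. There $H^D$ and the derivatives in property 4 are bounded by a polynomial in $(D\tau^{1/3})^{-1}$ times $\exp(-c/(D\tau^{1/3}))$, and hence by a constant. This proves property 4.

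Now test the equation for $v_m$ with $\phi_m=m^pD_m^{3/2}H^{D_m}$ on $[0,t]$, and sum over $m\le M$. Since $D_m$ is nonincreasing, property 1 gives
$$\phi_{i+j}-\phi_i-\phi_j\le((i+j)^p-i^p-j^p)D_i^{3/2}H^{D_i}.$$
Let $U_p=\sum_{m\le M}m^pD_m^{3/2}v_m$. Let $\iota\to0$, using property 3 at Lebesgue points $y$. With (18) and properties 2 and 4, we obtain for almost every $t$
$$c\|U_p(t)\|_\infty\le C+C\int_0^t\|U_p\|_1ds+\sup_{y,\iota}\int_0^t\!\!\int\sum_{\substack{i\ge j\\ i+j\le M}}K(i,j)v_iv_j\big((i+j)^p-i^p-j^p\big)D_i^{3/2}H^{D_i}.$$

For $p=1$ the last term vanishes. The mass bound then gives $U_1\le C$.

For $p=3$ and $i\ge j$, use $K(i,j)\le Ci^{1/3}$ and $D_j\ge D_i\ge ci^{-1/3}$:
$$K(i,j)\big((i+j)^3-i^3-j^3\big)\le Ci^{7/3}j\le C\,i^3D_i^{1/2}\cdot jD_j^{3/2}.$$
The last integrand is therefore at most $CU_1U_3\sup_DD^{1/2}H^D$. By property 2,
$$\|U_3(t)\|_\infty\le C+C\int_0^t\|U_3\|_\infty ds.$$
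Since $U_3\le M^2U_1$ is bounded, Gronwall's lemma gives $U_3\le C$ uniformly in $M$. Finally, $m^2\le Cm^3D_m^{3/2}$. ∎

### 6.3 Comparing two solutions

**Proposition 12.** *Solutions of (4) conserve mass and are pathwise unique.*

*Proof.* By Lemma 11, $\sum_{i,j}(i+j)K(i,j)u_iu_j$ is bounded. We may therefore sum (4) with $\varphi=1$ against $m$, which gives conservation of mass.

For uniqueness we use the weighted $L^1$ argument of [20, 19]. Let $u,u'$ be solutions with the same $W$. Put $w=u-u'$ and $\bar u=(u+u')/2$. Apply Lemma 10(b) to each $w_m$, obtaining functions $\varsigma_m$. By Lemma 11 the following sums converge absolutely:
$$\begin{aligned}\sum_mm\varsigma_m(\mathcal C_m(u)-\mathcal C_m(u'))&=\sum_{i,j}K(i,j)w_i\bar u_j\big((i+j)\varsigma_{i+j}-i\varsigma_i-j\varsigma_j\big)\\&\le2\sum_{i,j}jK(i,j)|w_i|\bar u_j\\&\le C\Big(\sum_jj^2\bar u_j\Big)\sum_ii|w_i| .\end{aligned}\tag{19}$$
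Gronwall's lemma, applied pathwise to $\sum_m m\|w_m\|_1$, gives $w=0$. ∎

## 7. Proofs of the main results

**Proof of Theorem 1.** Take any two subsequences $\mu^N$ and $\mu^{N'}$. The triple $(\mu^N,\mu^{N'},W)$ is tight. By the proof of Proposition 9, every limit consists of two solutions driven by the same $W$ in their joint filtration. By Proposition 12 they coincide.

The Gyöngy–Krylov criterion [21, Lemma 1.1] states that a sequence in a Polish space converges in probability if every pair of subsequences has a joint limit in law carried by the diagonal. Hence $\mu^N$ converges in probability. Its limit solves (4) by Proposition 9. The limit has continuous paths, so the convergence is uniform on $[0,T]$. ∎

**Proof of Corollary 2.** The limiting noise does not depend on $\ell$. The structure function becomes $\ell^\xi b(r/\ell)$. Since $b(r)\le\gamma r^2$ and $b(r)\sim\gamma r^2$ at $0$, a change of variables in (3) gives
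$$K_\ell\le K_*:=12\pi\gamma(r_m+r_n)^3\le C(m+n),\qquad K_\ell\to K_*\ \text{ pointwise}.$$
By Lemma 11, $\sum_m m^3u_m^\ell\le C$ uniformly in $\ell$.

Compare $u^\ell$ and $u^{\ell'}$ as in (19). The difference between the kernels adds at most
$$\sum_{i,j}(i+j)|K_\ell-K_{\ell'}|(i,j)\,u_i^{\ell'}u^{\ell'}_j\le C\sup_{i,j}\frac{|K_\ell-K_{\ell'}|(i,j)}{(i+j)^2},$$
which tends to $0$ as $\ell,\ell'\to\infty$. By Gronwall's lemma, $u^\ell$ is Cauchy in the stated norm. The moment bound lets us pass to the limit in (4). In (B), Proposition 12 uses only $K\le C(m+n)$, so the limit is the unique solution with kernel $K_*$. ∎
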